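\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\pp}{\mathbf p}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cone}{Cone}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}{Proposition}

\title{Slopes of overconvergent forms on unitary Shimura varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction.}

Fix a prime $p$, and write $v$ for the valuation on $\C_p$ with $v(p)=1$.
The slopes of a compact operator are the valuations of its non-zero
eigenvalues. For $U_2$ on overconvergent cusp forms of level~1 and weight~0,
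Buzzard and Calegari~\cite{BC} showed that the $j$th slope is
$$1+2v\big((3j)!/j!\big)=4j+O(\log j).$$
At a weight $w$ near the boundary of weight space, Buzzard and
Kilford~\cite{BK} found $j\,v(w)$ instead. Calegari~\cite{Ca} has proposed
regarding such growth rates as a $p$-adic form of Weyl's law. For $\GL_2$ they
are now explained in many cases by the ghost conjecture~\cite{BP,LTXZ,Wang}.
For Shimura varieties attached to larger groups, such as Picard modular
surfaces, there are polynomial upper bounds for the number of small
slopes~\cite{Urban}, but we have found no asymptotic formula in the
literature.

We prove such a formula for unitary Shimura varieties of any dimension and
signature, compact or not. It holds for every $p$ with a split place of degree
one, with no hypothesis on residual Galois representations, and on all of
weight space apart from a set of Hausdorff dimension zero.

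Let $F/F^+$ be a CM extension, and let $G/\Q$ be the restriction of scalars of
the unitary group of a Hermitian space of dimension $n+1\ge2$. Let
$\mathfrak p$ be a place of $F^+$ which splits in $F$ and has
$F^+_{\mathfrak p}=\Q_p$, so that $G_{\Q_p}=\GL_{n+1}\times G'$. Let $Y$ be the
locally symmetric variety of $G$ whose level is parahoric of type $(1,n)$ at
$\mathfrak p$, and a fixed neat subgroup $K^{\mathfrak p}$ elsewhere. Write $q$
for its complex dimension and $\chi(Y)$ for its Euler characteristic. One has
$(-1)^q\chi(Y)>0$ by~\cite{Harder}.

Fix an irreducible algebraic representation $W$ of $\GL_n\times G'$. A
\emph{weight} is a continuous character $\kappa:\Z_p^\times\to\C_p^\times$. To
$\kappa$ and $W$ one attaches overconvergent homology groups $H_i(Y,A_\kappa)$
and an operator $U$, associated to $\mathrm{diag}(1,p,\dots,p)$; see Section~2.
Their finite slope parts are dual to those of the overconvergent cohomology
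used to build parabolic eigenvarieties~\cite{BW}. Let $N_i(\kappa,h)$ be the
number of slopes of $U$ on $H_i(Y,A_\kappa)$ which are at most $h$, counted
with multiplicity.

The answer depends on the distance from $\kappa$ to the integers. Put
$(\pp,e)=(p,1)$ if $p$ is odd, and $(\pp,e)=(4,3)$ if $p=2$. Choose an integer
$k_0$ such that $\kappa(x)=x^{k_0}$ on roots of unity. The coordinate
$w=\kappa(1+\pp)(1+\pp)^{-k_0}-1$ identifies the component of weight space
containing $\kappa$ with the open unit disc $\DD$. The integer weights
$x\mapsto x^k$ in it have closure $Z=p^e\Z_p$. Let $dy$ be the Haar probability
measure on $Z$, and for $0<\rho\le\infty$ set
$$\beta=\int_Z v(y)\,dy=\frac{\pp}{p-1},\qquad
\vartheta(\rho)=\frac1\beta\int_Z\min(\rho,v(y))\,dy .$$
Finally put
$$\rho(w)=\max_{y\in Z}v(w-y),\qquad \theta(\kappa)=\theta(w)=\vartheta(\rho(w)).$$
Thus $0<\theta\le1$, with $\theta=1$ on $Z$, and $\theta(w)=v(w)/\beta$ on the
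annulus $v(w)<e$.

\begin{theorem}\label{main}
Suppose that $W$ has regular highest weight. For all weights $\kappa$ outside a
set of Hausdorff dimension zero, as $h\to\infty$,
$$N_q(\kappa,h)=\frac{|\chi(Y)|\dim W}{n!}\left(\frac h{\theta(\kappa)}\right)^n
+O_\kappa\big(h^{n-1/4}\log h\big),$$
and $N_i(\kappa,h)=O_\kappa(h^{n-1/2}\log^2h)$ for $i\ne q$.
\end{theorem}

Regularity is needed only to separate the degrees. We first prove the following.

\begin{theorem}\label{euler}
Let $W$ be arbitrary. For all weights $\kappa$ outside a set of Hausdorff
dimension zero,
$$\sum_i(-1)^iN_i(\kappa,h)=\frac{\chi(Y)\dim W}{n!}
\left(\frac h{\theta(\kappa)}\right)^n+O_\kappa\big(h^{n-1/4}\log h\big).$$
\end{theorem}

Write $\gamma=|\chi(Y)|\dim W/n!$. Inverting the counting function gives

\begin{cor}\label{jth}
In the situation of Theorem~\ref{main}, the $j$th slope in degree $q$ is
asymptotic to $\theta(\kappa)(j/\gamma)^{1/n}$.
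\end{cor}

Near the boundary, then, the slopes are asymptotically proportional to $v(w)$.
This is an asymptotic version of Coleman's spectral halo. For $p=2$ the ratio
of boundary slopes to central slopes is $v(w)/4$, just as in the two formulas
with which we began.

There is also a consequence for classical forms. For large $k$, let $\mathbf V_k$
be the irreducible algebraic representation of $G$ induced from $x^k$ and $W$.

\begin{cor}\label{classical}
Suppose that $W$ has regular highest weight. There is a constant $C$ with the
following property. For each large $h$, the number of slopes at most $h$ of $U$
on $H_q(Y,\mathbf V_k)$ differs from $\gamma h^n$ by at most $Ch^{n-1/4}\log h$,
except for a set of positive integers $k$ of upper density at most
$Ch^{n+2}p^{-\log^2\lfloor h\rfloor}$.
\end{cor}

{\bf Remark}. These results fall short of the formula of~\cite{BC} in two ways.
They are asymptotic, and they do not decide whether a prescribed weight, such as
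$\kappa=0$, is exceptional. Exceptional weights do exist in general
(Proposition~\ref{liouville}).

\medskip

Lower bounds for the Newton polygon of $U$ go back to Wan~\cite{Wan}. The idea of
matching such a bound against a determinant computed at a wildly ramified
classical weight is due to Wan, Xiao and Zhang~\cite{WXZ} and to Liu, Wan and
Xiao~\cite{LWX}. Ye~\cite{Ye} carried it over to definite unitary groups at
Iwahori level, and obtained upper and lower bounds of the same order near the
boundary. That is the closest earlier work in higher rank.

We add two things. The first is a finite complex computing the homology, chosen
so that the Weyl law holds on \emph{each term}; this controls the cancellation
between degrees. The second is an inequality for power series which transports
information from the boundary to the rest of weight space. It forces most zeros
of suitable coefficients of $\det(1-TU)$ to lie near the integer weights, as the
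ghost series of Bergdall and Pollack~\cite{BP} would suggest.

\section{The Weyl Law}

We work on one component $\DD$ of weight space. Write $W=W_0\otimes W_1$, where
$(\sigma,W_0)$ is a representation of $\GL_n$ and $W_1$ is one of $G'$. Let $\OO$
be the ring of integers of a finite extension of $\Q_p$ over which both are
defined. Fix a model of $\sigma$ over $\OO$, and a $K^{\mathfrak p}$-stable
lattice in $W_1$.

We write matrices in blocks of sizes $1$ and $n$:
$$g=\begin{pmatrix}a&b\\c&d\end{pmatrix},\quad
t=\begin{pmatrix}1&0\\0&p\end{pmatrix},\quad
u(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\quad
\bar u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}.$$
Let $K=\GL_{n+1}(\Z_p)$, and let $Q\subset K$ be defined by $b\equiv0\bmod p$. This
is the level of $Y$ at $\mathfrak p$. The group $Q'=tQt^{-1}$ is the subgroup of
$K$ defined by $c\equiv0\bmod p$. It has the same index in $K$ as $Q$.

Let $A_\kappa^r$ be the Banach space of functions $f:\Z_p^n\to W_0\otimes\C_p$
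which are rigid analytic on each coset of $p^r\Z_p^n$, with the Gauss norm. For
$g\in Q$ put $gz=(c+dz)/(a+bz)$ and
$$(f|g)(z)=\kappa(a+bz)\,\sigma\big(d-(gz)b\big)^{-1}f(gz),\qquad (f|t)(z)=f(pz).$$
We take $r$ so large that $\kappa(1+p^{r+1}x)$ is a convergent power series in $x$
with integral coefficients. Then $Q$ acts on the right by isometries, $t$ acts
compactly with norm~1, and $f|g|t=f|t|(t^{-1}gt)$ for $g\in Q\cap Q'$.

Let $X$ be the symmetric space of $G$. Give $G(\A_f)$ the discrete topology, and
let $\mathcal C$ be the singular chain complex of
$G(\Q)\backslash X\times G(\A_f)/K^{\mathfrak p}$ with coefficients in the lattice
in $W_1$. It is a complex of left $\OO[\GL_{n+1}(\Q_p)]$-modules. By definition
$H_i(Y,A_\kappa)$ is the homology of $A^r_\kappa\otimes_Q\mathcal C$, and
$$U(f\otimes x)=\sum_{c\in\{0,\dots,p-1\}^n}f|u(c)|t\otimes t^{-1}u(c)^{-1}x .$$

As usual~\cite{AS,Urban}, one replaces $\mathcal C$ by a finite complex. We need
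a particular choice, which is constructed in the appendix.

\begin{lemma}\label{model}
There are a bounded complex $C$ of finite free $\OO[K]$-modules, a homotopy
equivalence $\iota:C\to\mathcal C$ over $\OO[K]$, and an \emph{isomorphism} of
complexes $\tau:C\to C$, such that
$$\tau(gx)=(t^{-1}gt)\,\tau(x)\qquad(g\in Q'),$$
and such that $\iota\tau$ and $t^{-1}\iota$ are homotopic through a homotopy with
the same equivariance.
\end{lemma}

From now on $U$ denotes the chain map
$$U(f\otimes x)=\sum_cf|u(c)|t\otimes\tau\big(u(c)^{-1}x\big)$$
of $A^r_\kappa\otimes_QC$. It induces the previous operator on homology. Let $r_i$
be the rank of $C_i$ over $\OO[Q]$, and put $M_i=r_i\dim W_0$. Then
\begin{equation}\label{chi}
\sum_i(-1)^iM_i=\chi(Y)\dim W .
\end{equation}
In degree $i$, the operator $U$ is an $r_i\times r_i$ matrix whose entries are
$\OO$-linear combinations of maps $f\mapsto f|u(c)|t|g$ with $g\in Q$. So it is
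compact, and by~\cite{Serre} it has a characteristic series
$F_i(w,T)=\det(1-TU)$.

Since $U$ maps $A^{r+1}_\kappa\otimes_QC$ into $A^r_\kappa\otimes_QC$, neither
$F_i$ nor the finite slope homology depends on $r$. The construction works over
affinoids in $\DD$ (see \cite[\S2]{Buzzard}), so the coefficients of $F_i$ are
analytic in $w$. They are bounded by~1, and therefore lie in $\OO[[w]]$.

By a \emph{Fredholm series} we shall mean a series $F=\sum_Nc_N(w)T^N$ with $c_0=1$
and $c_N\in\OO[[w]]$, which is analytic on $\DD\times\A^1$. Its slopes at $w$ are
those of its Newton polygon. Put
$$\Phi_F(w,h)=\max_N\big(Nh-v(c_N(w))\big)=\sum_{\text{slopes }s}\max(h-s,0).$$
This is additive in $F$, and non-negative, increasing and convex in $h$. Its right
derivative is the number $N_F(w,h)$ of slopes at most $h$.

\begin{lemma}\label{upper}
Uniformly for $y\in Z$ and $h\ge1$,
$$\Phi_{F_i}(y,h)\le M_i\frac{h^{n+1}}{(n+1)!}+O(h^n).$$
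\end{lemma}

\begin{proof}
For these weights we may take $r=0$. Indeed $\kappa(a+bz)=\kappa(a)(1+bz/a)^s$
for some $s\in\Z_p$, and the binomial series has integral coefficients.

Let $1\le R<p$. On the polydisc $|z|\le R$ we have $|bz|<1$ and $|gz|\le R$ for
$g\in Q$, and the entries of $(gz)b$ have absolute value less than~1. So $Q$
preserves the Gauss norm of radius $R$. If $f$ has norm at most~1 on the unit
polydisc, then $f|u(c)|t|g$ therefore has norm at most~1 on $|z|\le R$. Letting
$R\to p$, we see that its coefficient of $z^\nu$ is divisible by $p^{|\nu|}$.

In the monomial basis, the $M_i$ rows of $U$ indexed by $\nu$ are thus divisible
by $p^{|\nu|}$. Up to sign, $c_N$ is the sum of the principal $N\times N$ minors.
Hence $\Phi_{F_i}(y,h)\le M_i\sum_\nu\max(h-|\nu|,0)$, where $\nu$ runs over
$\Z_{\ge0}^n$.
\end{proof}

For the opposite inequality we use classical weights. Let $\mathcal W$ be the
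homogeneous vector bundle on $\PP^n$ defined by the automorphy factor
$\sigma(d-(gz)b)^{-1}$, and put $V_k=H^0(\PP^n,\mathcal W(k))$. For large $k$ this
is an irreducible representation of $\GL_{n+1}$, and $\mathbf V_k=V_k\otimes W_1$.

We view $V_k$ as a space of $W_0$-valued polynomials in $z$. It is graded by
degree, and $f\mapsto f|t$ is a scalar multiple of the algebraic action of $t$.
The trivialisation of $\mathcal W$ on the affine chart and its inverse have poles
of finite order at infinity. So there is an integer $m\ge0$, independent of $k$,
such that
\begin{equation}\label{sandwich}
\{f:\deg f\le k-m\}\subset V_k\subset\{f:\deg f\le k+m\}.
\end{equation}

Let $\kappa=x^k\psi$, where $\psi$ is trivial on $1+p^{r+1}\Z_p$. Let
$B_k\subset A^r_\kappa$ consist of the functions which agree on each coset of
$p^r\Z_p^n$ with an element of $V_k$. It is stable under $Q$ and $t$.

\begin{lemma}\label{control}
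The map $B_k\otimes_QC\to A^r_\kappa\otimes_QC$ is an isomorphism on the parts of
slope less than $k-m$.
\end{lemma}

\begin{proof}
Let $f$ have norm at most~1, and expand $f|t$ in the local coordinate of a coset
of $p^r\Z_p^n$. The terms of degree $j$ are divisible by $p^j$. By
\eqref{sandwich}, those of degree at most $k-m$ give an element of $B_k$. So $U$
has norm at most $p^{-(k-m)}$ on the quotient complex.
\end{proof}

Now fix a character $\psi$ of conductor $p\pp$ which is trivial on roots of unity.
Take $p^r=\pp$, and let $k$ be an integer weight in $\DD$. Then $\psi(1+\pp)$ is a
primitive $p$th root of unity, so the coordinate $w_k$ of $x^k\psi$ has
$v(w_k)=1/(p-1)$.

\begin{lemma}\label{lower}
As $k\to\infty$,
$$\Phi_{F_i}(w_k,k-m)\ge M_i\,\pp^n\frac{k^{n+1}}{(n+1)!}-O(k^n).$$
\end{lemma}

\begin{proof}
We estimate the determinant of $U$ on $B_k\otimes_QC_i$. Define subgroups of $K$ by
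$$J=\{b\equiv0\bmod p,\ c\equiv0\bmod\pp\},\qquad
J'=tJt^{-1}=\{c\equiv0\bmod p\pp\}.$$
They have the same index, and $g\mapsto\psi(a)$ is a character of each.

Enlarge the scalars to contain the values of $\psi$, and choose a $K$-stable
lattice $V_k^\circ\subset V_k$. Let $K$ act on $L=V_k^\circ\otimes C_i$ by
$g(f\otimes x)=f|g^{-1}\otimes gx$, using the algebraic action on $V_k$. Write
$L_J$ and $L_{J'}$ for the largest quotients of $L$ on which $J$ and $J'$
respectively act by $\psi$. Both are free, of rank $r_i\pp^n\dim V_k$.

The group $Q$ permutes the cosets of $\pp\Z_p^n$ transitively, and $J$ is the
stabiliser of the zero coset. Extension by zero from that coset therefore
identifies $L_J\otimes\C_p$ with $B_k\otimes_QC_i$. If $f$ is supported on the zero
coset, only $c=0$ contributes to $U(f\otimes x)$, and $f|t$ is supported on $p^n$
cosets. Translating these back to zero, and using $tu(c)=u(pc)t$, we find that
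$U=DS$, where
$$S:L_J\to L_{J'},\quad
S\xi=\sum_{c\in\pp\Z_p^n/p\pp\Z_p^n}u(c)^{-1}\xi,
\qquad D(f\otimes x)=f|t\otimes\tau x .$$

Since $\tau$ is an isomorphism, it takes an $\OO[J']$-basis of $C_i$ to an
$\OO[J]$-basis. In suitable bases of $L_{J'}$ and $L_J$, the matrix of $D$ is
therefore the sum of $r_i\pp^n$ copies of the matrix of $t$ on $V_k$.

The map $S$ is the transfer from $J$ to $J\cap J'$, followed by projection. The
analogous map in the other direction is
$S'\xi=\sum_{b\in\{0,\dots,p-1\}^n}\bar u(b)^{-1}\xi$. For $b\in\Z_p^n$ and
$c\in\pp\Z_p^n$,
$$\bar u(b)^{-1}u(c)^{-1}\bar u(b)=
\begin{pmatrix}1+bc&(bc)b\\-c&1-cb\end{pmatrix}\in J .$$
Hence
$$S'S\xi=\sum_b\Big(\sum_c\psi(1+bc)\Big)\bar u(b)^{-1}\xi=p^n\xi,$$
because $c\mapsto\psi(1+bc)$ is a non-trivial character unless $b=0$. Both $S$ and
$S'$ are integral, so $v(\det S)$ is at most $n$ times the rank.

Let $f$ run over a homogeneous basis of $V_k$. We have shown that the slopes of
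$U$ on $B_k\otimes_QC_i$ have sum at most $r_i\pp^n\sum_f(\deg f+n)$. They are
among the slopes of $F_i$ at $w_k$, so
$$\Phi_{F_i}(w_k,k-m)\ge r_i\pp^n\sum_f(k-m-n-\deg f).$$
The lemma now follows from \eqref{sandwich}.
\end{proof}

Lemmas~\ref{upper} and~\ref{lower} concern different parts of weight space. The
next lemma links them. Note that $\theta(w_k)=1/\pp$.

\begin{lemma}\label{potential}
Let $P\in\OO[[w]]$ and $H\ge0$, and suppose that $v(P(y))\ge H$ for all $y\in Z$.

\emph{(a)} We have $v(P(w))\ge\theta(w)H$ for all $w\in\DD$.

\emph{(b)} Suppose also that $\pp\,v(P(w_*))\le H+\delta$ for some $w_*$ with
$v(w_*)=1/(p-1)$. Let $w\in\DD$ and $\ell\ge1$ be such that $v(w-z)\le\ell$ for
every zero $z\in\DD$ of $P$. Then
$$v(P(w))-\theta(w)H\le
\begin{cases}C_w\,\ell\,\delta&\text{if }w\notin Z,\\
C\,\ell\,(p^{-j}H+p^j\delta)&\text{if }w\in Z,\text{ for every integer }j\ge2.
\end{cases}$$
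Here $C$ depends only on $p$, and $C_w$ only on $p$ and $w$. For
$0<\epsilon\le1/(p-1)$, there are at most $(H+\delta)/\epsilon$ zeros with
$v(z)\ge\epsilon$.
\end{lemma}

\begin{proof}
We may assume $P\neq0$. By Weierstrass preparation,
$v(P(w))=\mu+\sum_zv(w-z)$, where $\mu\ge0$ and $z$ runs over the finitely many
zeros, with multiplicity. For $y\in Z$ and $0<\rho<\infty$, the Gauss valuation of
$P$ on the disc $v(w-y)\ge\rho$ is
$$V(y,\rho)=\mu+\sum_z\min(\rho,v(y-z)).$$
We claim that
\begin{equation}\label{Vlow}
V(y,\rho)\ge\vartheta(\rho)H .
\end{equation}
This gives (a), on taking $\rho=\rho(w)$ and $y$ a point of $Z$ nearest to $w$.

To prove it, translate so that $y=0$. Repeated division gives
$P=\sum_ja_jP_j$, with $a_j\in\OO$ and $P_j=\prod_{0\le i<j}(w-p^ei)$. Then
$P(p^ex)=\sum_ja_jp^{ej}j!\binom xj$. By Mahler's theorem
$v(a_j)+ej+v(j!)\ge H$. As $\beta=e+1/(p-1)$, we get
$$v(a_j)\ge\max(0,H-\beta j)\ge\vartheta(\rho)(H-\beta j).$$
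For each $s$, at least $j/p^s$ of the integers $0\le i<j$ are divisible by $p^s$.
So the Gauss valuation of $P_j$ is
$\sum_{i<j}\min(\rho,e+v(i))\ge j\beta\vartheta(\rho)$. This proves \eqref{Vlow}.

For (b), put
$$a(z)=\min(\beta,\pp\,v(z)),\qquad b(z)=\int_Zv(y-z)\,dy=\beta\theta(z).$$
If $v(z)<e$, then $b(z)=v(z)<a(z)$. If $v(z)\ge e$, then $a(z)=\beta$. So
$b(z)\le a(z)$, with equality only for $z\in Z$. Since
$\pp\,v(w_*-z)\ge a(z)$, our two hypotheses give
$$H\le\mu+\sum_zb(z),\qquad \pp\mu+\sum_za(z)\le H+\delta .$$
The second inequality gives the stated bound on the number of zeros. Subtracting
the first from it,
\begin{equation}\label{deficit}
(\pp-1)\mu+\sum_z\big(a(z)-b(z)\big)\le\delta .
\end{equation}

Call a zero \emph{outer} if $v(z)<1/(p-1)$. For such a zero
$a(z)-b(z)=(\pp-1)v(z)$, so $\mu+\sum_{\text{outer}}v(z)\le\delta$. There are at
most $(H+\delta)/\beta$ other zeros, and each satisfies
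$\int_Z\min(\rho,v(y-z))\,dy\le\beta\vartheta(\rho)$. Hence
$$\int_ZV(y,\rho)\,dy\le\vartheta(\rho)H+2\delta .$$
The function $V(y,\rho)-\vartheta(\rho)H$ is non-negative by \eqref{Vlow}, and it
is constant on cosets in $Z$ of measure at least $p^{-\rho}$. Therefore
\begin{equation}\label{Vup}
V(y,\rho)\le\vartheta(\rho)H+2p^\rho\delta .
\end{equation}

Suppose that $w\notin Z$. Put $\rho=\rho(w)$, and let $y\in Z$ be nearest to $w$.
Then
$$v(P(w))=V(y,\rho)+\sum_z\max(v(w-z)-\rho,0).$$
A zero with $v(w-z)>\rho$ has $v(z)=v(w)$ and $\rho(z)=\rho$. It thus contributes
$a(w)-b(w)>0$ to \eqref{deficit}, so there are $O_w(\delta)$ such zeros. With
\eqref{Vup} this proves the first case.

Suppose that $w\in Z$. By \eqref{Vlow} and \eqref{Vup}, the number of zeros with
$v(w-z)\ge j$ is at most
$$V(w,j)-V(w,j-1)\le\big(\vartheta(j)-\vartheta(j-1)\big)H+2p^j\delta
=O(p^{-j}H+p^j\delta).$$
The difference $v(P(w))-V(w,j)$ is at most $\ell$ times this number, and
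$V(w,j)\le H+2p^j\delta$.
\end{proof}

Say that a Fredholm series $F$ is \emph{extremal of mass $M$} if, writing
$\Psi(h)=Mh^{n+1}/(n+1)!$, the following two conditions hold.
\begin{itemize}
\item[(i)] $\Phi_F(y,h)\le\Psi(h)+O(h^n)$, uniformly for $y\in Z$ and $h\ge1$.
\item[(ii)] For each large $h$ there is $w_*$ with $v(w_*)=1/(p-1)$ and
$\pp\,\Phi_F(w_*,h/\pp)\ge\Psi(h)-O(h^n)$.
\end{itemize}
By Lemmas~\ref{upper} and~\ref{lower}, $F_i$ is extremal of mass $M_i$. For (ii)
one takes $w_*=w_k$, with $k$ as large as possible subject to $k-m\le h/\pp$.

\begin{proposition}\label{weyl}
Let $F$ be extremal of mass $M$. For each large integer $h$ there is a union $X_h$
of $O(h^{n+2})$ discs of radius $p^{-\log^2h}$ with the following properties. Let
$w\in\DD$ and $\theta=\theta(w)$. Then
\begin{equation}\label{up}
\theta^{-1}\Phi_F(w,\theta x)\le\Psi(x)+O(x^n)\qquad(x\ge1).
\end{equation}
If $w\notin X_h$ and $v(w)\ge1/h$, then moreover
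\begin{align}
\theta^{-1}\Phi_F(w,\theta h)&\ge\Psi(h)-O_w(h^{n+1/2}\log^2h),\label{down}\\
N_F(w,\theta h)&=Mh^n/n!+O_w(h^{n-1/4}\log h).\label{count}
\end{align}
The implied constants are uniform for $w\in Z$.
\end{proposition}

\begin{proof}
Let $\Psi^+(x)=\Psi(x)+Cx^n$ be the bound in (i). On $Z$ we have
$v(c_N)\ge\max(0,Nx-\Psi^+(x))$ for every $N$. Lemma~\ref{potential}(a) then gives
$N\theta x-v(c_N(w))\le\theta\Psi^+(x)$, which is \eqref{up}.

Take $w_*$ as in (ii), and let $N$ attain the maximum defining
$\Phi_F(w_*,h/\pp)$. Then
$$Nh-\pp\,v(c_N(w_*))\ge\Psi^+(h)-\delta,\qquad\delta=O(h^n).$$
By \eqref{up} at $w_*$ we have $N\le(\pp/h)\,\Phi_F(w_*,2h/\pp)=O(h^n)$. So
Lemma~\ref{potential}(b) applies to $P=c_N$, with
$H=\max(0,Nh-\Psi^+(h))=O(h^{n+1})$.

Let $X_h$ be the union of the discs of radius $p^{-\log^2h}$ about the zeros of
$c_N$ with $v(z)\ge1/h$. There are $O(h^{n+2})$ of these. For $w$ as in the
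statement we may take $\ell=\log^2h$, and we take $p^j$ of size $\sqrt h$. This
gives
$$\Phi_F(w,\theta h)\ge N\theta h-v(c_N(w))
\ge\theta\min\big(Nh,\Psi^+(h)\big)-O_w(h^{n+1/2}\log^2h).$$
Since $Nh\ge\Psi^+(h)-\delta$, we obtain \eqref{down}.

Finally, $\phi(x)=\theta^{-1}\Phi_F(w,\theta x)$ is convex, with right derivative
$N_F(w,\theta x)$. For $0<\eta\le h/2$, therefore,
$$\frac{\phi(h)-\phi(h-\eta)}\eta\le N_F(w,\theta h)\le\frac{\phi(h+\eta)-\phi(h)}\eta .$$
Use \eqref{down} at $h$, and \eqref{up} at $h\pm\eta$. We find that
$$N_F(w,\theta h)-\Psi'(h)=O_w\big(\eta h^{n-1}+\eta^{-1}h^{n+1/2}\log^2h\big).$$
Now choose $\eta=h^{3/4}\log h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{euler}]
For every $s>0$ the series $\sum_hh^{n+2}p^{-s\log^2h}$ converges. So the set of
$w$ lying in infinitely many $X_h$ has Hausdorff dimension zero. Off this set,
\eqref{count} holds for all large integers $h$, and hence by monotonicity for all
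large real $h$.

Apply this to each $F_i$. The part of $A_\kappa^r\otimes_QC$ of slope at most $h$
is a complex of finite-dimensional spaces, so
\begin{equation}\label{alt}
\sum_i(-1)^iN_i(\kappa,h)=\sum_i(-1)^iN_{F_i}(w,h).
\end{equation}
The theorem follows from \eqref{chi}.
\end{proof}

It remains to show that the degrees $i\ne q$ contribute little. We first isolate
the factor of $F_i$ which comes from homology.

\begin{lemma}\label{factor}
There is a factorisation $F_i=E_iF_i'$ into Fredholm series with the following
properties. At every weight, the slopes of $E_i$ form a sub-multiset of those of
$U$ on $H_i(Y,A_\kappa)$. For each $h$ and each closed subdisc of $\DD$, we have
$N_{E_i}(w,h)=N_i(\kappa,h)$ for all but finitely many $w$ in that subdisc.
\end{lemma}

\begin{proof}
We use two standard facts. The first is that the zero locus of $\prod_iF_i$ has an
admissible cover by affinoids, each finite and flat over an affinoid
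$B\subset\DD$. Each of these cuts out a $U$-stable direct summand $P_\bullet$ of our
complex over $B$, consisting of finite projective modules, compatibly with base
change \cite[\S\S3--4]{Buzzard}. The second is that a Fredholm series is a product
of powers of irreducible ones, which define the irreducible components of its zero
locus, and that any subproduct is again analytic on $\DD\times\A^1$
(\cite[\S1.3]{CM}, \cite[\S4]{Conrad}). The coefficients of a subproduct lie in
$\OO[[w]]$, since all its slopes are non-negative.

We may take $B$ connected, so that its ring of functions is a Dedekind domain. The
polynomial $\det(1-TU\mid H_i(P_\bullet)/\text{torsion})$ divides
$\det(1-TU\mid P_i)$. These polynomials are compatible on overlaps. They define an
effective divisor on $\DD\times\A^1$ bounded by that of $F_i$, and hence a factor
$E_i$.

By the universal coefficient theorem, the fibre of $H_i(P_\bullet)$ at $w$ embeds
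in the homology of the fibre of $P_\bullet$. This gives the first property. The
homology of the fibre equals the fibre of $H_i(P_\bullet)/\text{torsion}$, unless
$w$ lies in the finite support of the torsion of $H_i(P_\bullet)$ or
$H_{i-1}(P_\bullet)$. Finitely many members of the cover contain all points of
slope at most $h$ over a closed subdisc. This gives the second property.
\end{proof}

\begin{lemma}\label{boundary}
Suppose that $W$ has regular highest weight, and let $Y'$ be a fixed finite
congruence cover of $Y$. Then $\dim H_i(Y',\mathbf V_k)=O(k^{n-1})$ for $i\ne q$.
\end{lemma}

\begin{proof}
We may work with cohomology, with coefficients in the dual representation $V$. For
large $k$, both $V$ and its dual have regular highest weight. For such
coefficients, Li and Schwermer~\cite{LS} prove that $H^i$ vanishes for $i<q$; here
we use that $G(\R)$ has a compact Cartan subgroup. By Poincar\'e duality,
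$H^i_c(Y',V)=0$ for $i>q$. So in these degrees $H^i(Y',V)$ embeds in the
cohomology of the Borel--Serre boundary.

Each of the finitely many faces of the boundary is a nilmanifold bundle over a
locally symmetric space for a Levi subgroup $M$ of a proper rational parabolic
subgroup~\cite{BS}. Let $\mathfrak n$ be the Lie algebra of its unipotent radical.
The fibres have cohomology $H^*(\mathfrak n,V)$, and the base has the homotopy type
of a finite complex. It therefore suffices to bound $\dim H^*(\mathfrak n,V)$.

By Kostant's theorem~\cite{Kostant}, this is a sum of a bounded number of
irreducible representations of $M$. Their highest weights are
$\pm k\varepsilon+O(1)$, where $\varepsilon$ is a weight of the standard
representation of $\GL_{n+1}$. Since $G$ has $\Q$-simple adjoint group, $M$ meets
$\GL_{n+1}$ in a proper Levi subgroup. So at most $n-1$ positive roots of $M$ pair
non-trivially with $\varepsilon$. Weyl's dimension formula gives the bound.
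\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{classical}]
Let $i\ne q$, and let $Y'$ have level $\ker(\psi|_J)$ at $\mathfrak p$. The homology
of $B_k\otimes_QC$ is a direct summand of $H_*(Y',\mathbf V_k)$. So
Lemmas~\ref{control}, \ref{factor} and~\ref{boundary} give
$$\Phi_{E_i}(w_k,k-m)\le k\dim H_i(Y',\mathbf V_k)=O(k^n).$$
Hence Lemma~\ref{lower} holds for $F_i'$ as well as for $F_i$. So does
Lemma~\ref{upper}, because $\Phi_{F_i'}\le\Phi_{F_i}$. Thus $F_i'$ is extremal, of
the \emph{same} mass $M_i$.

Subtract \eqref{down} for $F_i'$ from \eqref{up} for $F_i$, both at $2h$. For $w$
outside the set $X_{2h}$ attached to $F_i'$, and $h$ large, we obtain
\begin{equation}\label{small}
N_{E_i}(w,\theta h)\le\frac{\Phi_{E_i}(w,2\theta h)}{\theta h}
=O_w(h^{n-1/2}\log^2h).
\end{equation}
As before, this holds for all large $h$ if $w$ lies outside a set of Hausdorff
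dimension zero. By Lemma~\ref{factor}, $N_{E_i}(w,\cdot)=N_i(\kappa,\cdot)$ outside
a countable set. Together with Theorem~\ref{euler}, this proves
Theorem~\ref{main}.

For the corollary, first let $h$ be an integer, and exclude the integer weights
lying in the sets $X_h$ and $X_{2h}$ used above. Integers equidistribute in $Z$, so
these have upper density $O(h^{n+2}p^{-\log^2h})$. Exclude also the finitely many
$k$ which satisfy $k-m\le h$, or which are exceptional for $h$ in
Lemma~\ref{factor}. For the remaining $k$, the estimates \eqref{count} and
\eqref{small} hold with $\theta=1$ and with uniform constants. Now use
\eqref{alt}, and Lemma~\ref{control} with $\psi=1$ and $r=0$. For real $h$, apply
this to $\lfloor h\rfloor$ and $\lceil h\rceil$.
\end{proof}

\section{Extensions and Limitations}

\subsection{Can the exceptional set be removed?}

Not in general, even for the smallest groups.

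\begin{proposition}\label{liouville}
Suppose that $n=1$, that $G(\R)$ is compact, and that $W$ is trivial. For $\kappa$
in a dense $G_\delta$ subset of $Z$, the ratio $N_0(\kappa,h)/h$ has no finite
limit.
\end{proposition}

\begin{proof}
Here $Y$ is a finite set, with $(p+1)d$ elements, where $d$ is the number of points
at level $K$. Put $s=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$\omega=st$, so that $\omega$ normalises $Q$. On $H_0(Y,V_k)$ we have
$U=\omega\circ R$, where $R$ is the operator of the double coset $QsQ$.

The operator $1+R$ factors through level $K$, so its kernel has codimension at most
$d(k+1)$. The operator $\omega^2$ is $p^k$ times a central operator of finite
order. Hence $\ker(1+R)\cap\omega\ker(1+R)$ is stable under $\omega$, and has
dimension at least $(p-1)d(k+1)$. On it $U=-\omega$, with all slopes equal to
$k/2$.

By Lemma~\ref{upper} and the continuity of the $c_N$, the multiplicity of a given
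slope is locally constant on $Z$. So the slope $k/2$ has multiplicity at least
$(p-1)dk$ on a neighbourhood of the weight $k$. For each $j$, the union of these
neighbourhoods over $k\ge j$ is open and dense. By Baire's theorem, the
intersection over $j$ is dense. For $\kappa$ in this intersection, $N_0(\kappa,h)/h$
jumps by at least $2(p-1)d$ at arbitrarily large $h$.
\end{proof}

The neighbourhoods in this proof shrink very quickly with $k$. It seems reasonable
to hope that no integer weight is exceptional, but we cannot prove it.

\subsection{Other operators and other groups}

The proof of Theorem~\ref{euler} uses little about $G$ beyond the factor
$\GL_{n+1}$ at $p$. It does depend on the choice of parabolic subgroup, through
\eqref{sandwich}. On projective space the classical polynomials are, up to a
bounded error in the degree, exactly those which $t$ contracts least. This is why
a single determinant in Lemma~\ref{lower} matches the bound of Lemma~\ref{upper}.
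For other flag varieties, including those which arise for Siegel modular forms of
genus at least two, the corresponding two bounds have different leading constants.
Our argument gives no asymptotic formula there.

\section{Appendix: A finite complex with an invertible shift.}

We prove Lemma~\ref{model}. The algebra involved is familiar from simple homotopy
theory.

Since $K^{\mathfrak p}$ is neat, $K$ acts freely on
$G(\Q)\backslash X\times G(\A_f)/K^{\mathfrak p}$. The quotient is the interior of
a compact manifold with corners~\cite{BS}. A triangulation gives a bounded complex
$C^0$ of finite free $\OO[K]$-modules, and a homotopy equivalence
$\iota_0:C^0\to\mathcal C$ over $\OO[K]$.

Put $R=\OO[Q]$. Let $P$ be $C^0$ with its action restricted to $Q$. Let $P'$ be
$C^0$ with $g\in Q$ acting through $tgt^{-1}\in Q'$. These are complexes of finite
free $R$-modules. They have the same rank in each degree, because
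$[K:Q]=[K:Q']$; ranks are well defined since $R$ has an augmentation to $\OO$.
Composing $t^{-1}\iota_0$ with a homotopy inverse of $\iota_0$ gives a homotopy
equivalence $f:P'\to P$ over $R$.

The mapping cylinder of $f$ contains both $P'$ and $P$ as degreewise split
subcomplexes. The quotients are $\Cone(f)$ and $\Cone(\mathrm{id}_{P'})$. These are
bounded contractible complexes of projective modules, so both inclusions split as
maps of complexes. We obtain an isomorphism
$$P'\oplus\Cone(f)\cong P\oplus\Cone(\mathrm{id}_{P'}),$$
whose component $P'\to P$ is homotopic to $f$.

Call a complex \emph{elementary} if it is a finite direct sum of shifts of
$R\xrightarrow{1}R$. A bounded contractible complex of finite free modules is a sum
of shifts of complexes $L\xrightarrow{1}L$, where the $L$ are its modules of
cycles. By induction on the degree these modules are stably free. After adding a
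large elementary complex to both sides, we therefore have
$$P'\oplus E'\cong P\oplus E$$
with $E$ and $E'$ elementary. They have equal ranks in each degree, so each shift
of $R\xrightarrow{1}R$ occurs in them with the same multiplicity. Adding further
summands to both sides, we may assume that all these multiplicities are divisible
by $[K:Q]$.

There is then a sum $E^0$ of shifts of $\OO[K]\xrightarrow{1}\OO[K]$ which becomes
isomorphic to $E$ under the first action of $Q$, and to $E'$ under the second. Put
$C=C^0\oplus E^0$, and let $\iota$ be $\iota_0$ on $C^0$ and zero on $E^0$. The last
displayed isomorphism is now a map $\tau:C\to C$ with the required equivariance.
Since $E^0$ is contractible, $\iota\tau$ is homotopic to $t^{-1}\iota$.
\hfill$\square$

\end{document}
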